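\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Uniqueness in Law for Cyclically Catalytic\\ Super-Brownian Motion on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cyclically catalytic super-Brownian motion of Fleischmann and Xiong, driven by space-time white noise. Its uniqueness in law has been open for three or more types. On the circle we prove uniqueness for three types, for all times and all branching rates, from H\"older initial data with positive total density. For any number of types we prove uniqueness until the solution leaves an explicit open set, which contains every state with one strictly positive component. No duality is used. We represent the catalytic chain as a Boolean circuit of bounded depth, and control its sensitivity near the zero sets by H\aa stad's switching lemma.
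\end{abstract}

\begin{quote}\small
\textbf{MSC 2020}\quad Primary 60H15; secondary 60J68, 60K35, 68Q06.\\
\textbf{Keywords}\quad cyclically catalytic branching; uniqueness in law; space-time white noise; lookdown construction; switching lemma.
\end{quote}

\section{Introduction}

Consider a population of Brownian particles that branch critically. In one dimension its high-density limit, super-Brownian motion (SBM), has a density that solves
\begin{equation}\label{sbm}
\partial_tu=\tfrac12\Delta u+\sqrt{\gamma u}\,\dot W,
\end{equation}
where $\dot W$ is space-time white noise \citep{KS,Rei}. The Laplace functional determines its law. The same is true, after conditioning, when $\gamma$ is the density of an autonomous catalyst \citep{DF}.

Conditioning fails once the reactant acts back on its catalyst. For two mutually catalytic types, introduced by \citet{DP}, uniqueness in law was obtained from a self-duality \citep{Myt}. \citet{FX} introduced the cyclic model
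\begin{equation}\label{fx}
\partial_tu^j=\tfrac12\Delta u^j+\sqrt{\gamma_ju^ju^{j+1}}\,\dot W^j,\qquad j\in\mathbb Z/K\mathbb Z,
\end{equation}
with $\gamma_j>0$ and independent white noises. For $K\ge3$ no such duality is known, and the moments grow too fast for Carleman's criterion. Fleischmann and Xiong constructed a solution by Markov selection and left uniqueness open.

Later work treated simplified versions of \eqref{fx}. When space is a single point, \citet{DFX} proved strong uniqueness without mutation. \citet{DP2} proved weak uniqueness with state-dependent coefficients on
\[
S=\{x\in\mathbb R_+^K:\ x_j+x_{j+1}>0\text{ for all }j\}.
\]
\citet{XX} proved pathwise uniqueness when the inward drift dominates the noise, and they recall that uniqueness for \eqref{fx} itself is open. \citet{XX2} treated trace-class noise on an interval under a similar drift condition. These methods do not extend to white noise. Indeed, pathwise uniqueness fails already for \eqref{sbm} \citep{LS}, so uniqueness in law is the natural question.

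We study \eqref{fx} on a circle $\T$. A solution is a continuous nonnegative weak solution on some filtered probability space. Solutions exist by the usual approximation argument, and they are jointly H\"older continuous if the initial value is H\"older. The following is our main result.

\begin{theorem}[Three types]\label{thm:three}
Let $K=3$. Suppose that the initial value is H\"older continuous and that the sum of its components is strictly positive on $\T$. Then all solutions of \eqref{fx} have the same law on $C([0,\infty)\times\T;\mathbb R_+^3)$.
\end{theorem}

Call $v\in C(\T;\mathbb R_+^K)$ \emph{regular} if one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item some component of $v$ is strictly positive on $\T$;
\item $\T$ can be divided into finitely many closed arcs so that on each arc some component is strictly positive, and $v(x)\in S$ at every endpoint $x$.
\end{enumerate}
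The regular states form an open set. Let $\zeta$ be the exit time from this set, and let $(\F_t)$ be the canonical filtration.

\begin{theorem}[Any number of types]\label{thm:all}
Let $K\ge2$, and let the initial value be regular and H\"older continuous. Then, for every $t$, the laws of any two solutions of \eqref{fx} agree on $\F_t\cap\{\zeta>t\}$.
\end{theorem}

In case (i) nothing is required of the other $K-1$ types. They may all vanish on a common set. To our knowledge these are the first uniqueness results for \eqref{fx} with $K\ge3$. They do not settle the whole problem: we do not treat the real line, which is the setting of \citet{FX}, and for $K\ge4$ we do not go beyond $\zeta$.

The difficulty is that each catalytic step can turn an error $e$ into $\sqrt e$ near a zero set. Suppose that $u^0>0$. We represent $u^{K-1},\dots,u^1$ by particle systems whose genealogies have logarithmic length. Whether a given particle is alive is then a Boolean function of bounded depth in the branching decisions that depend on $u^0$. The switching lemma of \citet{Has} shows that few of these decisions matter, even though they are made adaptively. Hence the whole chain amplifies errors only by a power of a logarithm. A second particle system, for the fine fluctuations of $u^0$, gains a larger power of the logarithm and closes the loop. This use of circuit complexity is the main new idea.

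Several other ingredients are borrowed. The particle systems are finite versions of the lookdown constructions of \citet{DK} and \citet{KR}. They are attached to a solution as in \citet{DiF}. The change of drift follows the generalized couplings of \citet{KuS}, and the final count is a disagreement percolation \citep{BM}. The singular drift in Section \ref{sec7} is a spatial version of the coupling of \citet{ATW}.

Section \ref{sec2} introduces a localized equation and its particle approximation. Section \ref{sec3} states three conditions PC1--PC3 and shows that they imply uniqueness for the localized equation. Sections \ref{sec4}--\ref{sec6} verify them. Section \ref{sec7} reduces \eqref{fx} to the localized equation and proves both theorems. The appendix contains a matching lemma.

The letters $C,c$ denote positive constants that may vary between occurrences and do not depend on the parameter $N$ introduced below. An event holds \emph{w.h.p.} if its probability tends to one as $N\to\infty$.

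\section{The localized equation and its particle approximation}\label{sec2}

\subsection{The localized equation}

Let $\Sp$ be a finite disjoint union of circles and compact intervals, with Neumann boundary conditions. Its heat kernel $p_t$ and semigroup $P_t$ satisfy, by the method of images,
\begin{equation}\label{heat}
p_t\le C(1+t^{-1/2}),\qquad t\mapsto\sqrt t\,p_t(x,y)\text{ is nondecreasing}.
\end{equation}
Let $D_j\subset\Sp$ be finite unions of intervals, possibly empty, and put $A_j=\frac12\Delta-\1_{D_j}$. We consider
\begin{equation}\label{loc}
\partial_tu^j=A_ju^j+\1_{D_j}(f^j)^++\sqrt{2u^ju^{j+1}}\,\dot W^j,\qquad j=0,\dots,K-1,
\end{equation}
with $u^K=u^0$ and a delayed source
\begin{equation}\label{delay}
f^j(t,x)=f^j_0(t,x)+\sum_i\sum_{y\in Y}\int_0^tg^{ji}_y(t-s,x)u^i_s(y)\dd s .
\end{equation}
Here $Y\subset\Sp$ is finite, $f_0^j$ is H\"older, and the kernels are $C^1$ with $|g^{ji}_y(t,x)|\le Ce^{-c/t}$. The constant $2$ may be replaced by positive constants depending on $j$ and on the component of $\Sp$. This only multiplies the rates below by constants.

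For $R\ge1$, let $\tau_R$ be the first time that one of the strict inequalities
\[
u^0>1/R,\qquad u^j<R,\qquad 1/R<f^j<R\ \text{ on }D_j
\]
fails. Fix $R$, $T$, and a H\"older initial value with $\tau_R>0$. Fix $\alpha\in(0,1/5]$ such that solutions and $f_0^j$ are $\alpha$-H\"older in $(t,x)$.

Let $N$ be a large power of $2$, and put
\begin{equation}\label{param}
L=\log N,\quad \eps=N^{-\alpha/3},\quad \nu=L^{-5K^2},\quad\eta=\nu^2,\quad\kappa=\eta^7,\quad\kappa_0=\eta\kappa^2 .
\end{equation}
Let $\varrho$ be the largest power of $2$ with $L(4\varrho)^\alpha\le\kappa$, and let $\lambda=\varrho^{-4}$. All these parameters except $\eps$ lie between $L^{-C}$ and $L^C$.

\subsection{Splitting the positive type}

Divide $[0,T]\times\Sp$ into $O(\varrho^{-2})$ rectangular \emph{cells} of duration $\varrho$ and width at most $\varrho$, compatible with the sets $D_j$. Choose a base point $z$ on the initial edge of each cell. On that cell set
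\[
\chi=\1\{u^1(z)\ge\kappa U_z\},
\]
where the $U_z$ are fresh uniform variables on $[2,3]$. Using an additional independent noise, write
\[
\sqrt{2u^0u^1}\,\dot W^0=\sqrt{2\kappa_0}\,\chi\dot B+\sqrt{2(u^0u^1-\kappa_0\chi)}\,\dot W^* ,
\]
with independent white noises $B,W^*$. Decompose $u^0=b+\eta w$, where $w_0=0$ and
\begin{align}
\partial_tw&=A_0w-\lambda\chi w+\eta^{-1}\sqrt{2(u^0u^1-\kappa_0\chi)}\,\dot W^*,\label{w}\\
\partial_tb&=A_0b+\1_{D_0}f^0+\lambda\eta\chi w+\sqrt{2\kappa_0}\,\chi\dot B.\label{b}
\end{align}
These definitions are used up to a stopping time $\tau$. It is the minimum of $\tau_{2R}$, the first time that $\max|w|\ge\eta$, and the first time that the space-time H\"older constant of $u$ reaches $L$ or that of $w$ reaches $\lambda^2$. Before $\tau$, we have $u^1\ge\kappa$ wherever $\chi=1$, so the square roots make sense.

\begin{lemma}\label{lem:tau}
$\Pp(\tau\le T,\ \tau<\tau_{2R})\to0$.
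\end{lemma}

\begin{proof}
Switch off the noises at $\tau$. Kolmogorov's criterion shows that the H\"older constant of $u$ is bounded in probability, and that the H\"older constant of $w$ is at most $C\lambda$ w.h.p. It remains to bound $|w|$.

Split the noise in the equation for $\eta w$ into its parts on $\{u^1\ge4\kappa\}$ and on $\{u^1<4\kappa\}$. Let $Z_1$ be the stochastic convolution of the first part with the semigroup of $A_0-\lambda$. Let $Z_2$ be that of the second part with the semigroup of $A_0$. The variance of $Z_1$ is $O(\lambda^{-1/2})$, and the noise coefficient of $Z_2$ is $O(\sqrt\kappa)$. The standard chaining estimate gives $|Z_1|\le\lambda^{-1/8}$ and $|Z_2|\le\kappa^{1/3}$ everywhere, w.h.p.

If $\chi(t,x)=0$, then $u^1<4\kappa$ in the backward cylinder of height and radius $\varrho$ at $(t,x)$. There $Z_1$ solves the damped heat equation without noise. Hence $|Z_1(t,x)|\le Ce^{-c\varrho\sqrt\lambda}=Ce^{-c/\varrho}$. The remainder $r=\eta w-Z_1-Z_2$ solves
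\[
\partial_tr=A_0r-\lambda\chi(r+Z_2)+\lambda(1-\chi)Z_1 .
\]
By the maximum principle, $|r|\le\sup|Z_2|+C\lambda e^{-c/\varrho}$. Thus $\sup|\eta w|=o(\eta^2)$ w.h.p.
\end{proof}

\subsection{The particle system}

Put $N_0=N$ and $N_{j+1}=N_j^{\lceil12/\alpha\rceil}$ for $0\le j\le K-2$. Let $t_k=kh$, where $h$ is a sufficiently large negative integer power of $N$, fixed in Section \ref{sec4}. All particles move as independent Brownian motions on $\Sp$.

Type $0$ is represented by \emph{lines}. Their initial positions and \emph{levels} form a unit Poisson process on $\Sp\times[0,N]$. Line $a$ has position $Y_a$ and a spin $s_a=\pm1$, initially a fair sign. For $j\ge1$, the particles of type $j$ start as a Poisson process with intensity $N_ju^j_0$. Define
\[
\hat w(x)=\frac1N\sum_as_a\,p_{1/N}(x,Y_a),\qquad
\hat u^j(x)=\frac1{N_j}\sum_{X\text{ of type }j}p_{1/N_j}(x,X).
\]
On $[t_k,t_{k+1})$ the dynamics use $\chi$ and the \emph{thresholds}
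\begin{equation}\label{thr}
u^0,\qquad\Theta^*=\frac{u^0-\kappa_0\chi/u^1}{1-w^2},\qquad f^1,\dots,f^{K-1},
\end{equation}
all evaluated at time $t_k$. Before $\tau$ the thresholds lie in $(1/3R,3R)$, and $|\Theta^*-u^0|\le C\eta$.

Write $N_j=2^n$, and let $m_0=1$ and $m_i=2^{i-1}$ for $i\ge1$. Each particle of type $j$ has a \emph{class} $i\in\{0,\dots,n\}$. Initial particles and immigrants receive independent classes with probabilities $m_i/N_j$. Put $c_j=\hat u^{j+1}$ for $j\le K-2$, and let $c_{K-1}$ be the threshold $u^0$. The transitions are as follows.
\begin{enumerate}[label=(\alph*)]
\item A particle of type $j$ and class $i$ at $x$ gives birth at $x$. The child has class $i$ at rate $m_ic_j(x)$, and class $i'>i$ at rate $2m_{i'}c_j(x)$. At rate $4^im_i^{-1}c_j(x)$ the particle is \emph{demoted}: it dies and, if $i<n$, leaves one child of class $i+1$.
\item In $D_j$, particles of type $j\ge1$ are killed at rate $1$ and immigrate with intensity $N_jf^j$.
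\item For each pair of lines $a,a'$, the higher one copies the spin of the lower one at rate $2\eta^{-2}\Theta^*\hat u^1(Y_a)\dd\ell_{aa'}$. Here $\dd\ell_{aa'}=\delta(Y_a-Y_{a'})\dd t$ is their collision local time.
\item Each spin is replaced by a fair sign at rate $\lambda\chi+\1_{D_0}$.
\end{enumerate}
The \emph{generation} of a particle is its number of ancestors. The \emph{lineage} of a line runs backward in time, and jumps to the source line whenever it meets a copy onto its current line. The lineage, the events (d) and the initial spins determine the spin.

We use the following graphical construction, whose randomness is denoted by $\omega$. Events are proposed by Poisson clocks.
\begin{itemize}
\item If a rate contains a threshold, the clock runs as though the threshold were $4R$. Its ring $e$ carries a uniform \emph{mark} $a_e\in[0,4R]$. The \emph{coin} of $e$ is $\1\{a_e\le\Theta_e\}$, where $\Theta_e$ is the threshold at $e$. The ring is accepted only if its coin is $1$.
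\item Every ring that could create a particle defines a \emph{potential particle}, whether or not the ring is accepted. It has its own Brownian path and clocks. Its rings have an effect only while it is alive.
\item If a rate contains $\hat u^j$, there is a separate clock for each potential particle of type $j$, corresponding to its term in $\hat u^j$. Such a ring is accepted only if that particle is alive.
\item The events (d) are obtained from a clock of rate $\lambda$, thinned by $\chi$, and a clock of rate $1$ in $D_0$.
\end{itemize}
The potential particles and all rings are independent of the marks. The state of the system is a function of them, of the coins, and of $\chi$.

Finally, we introduce independent \emph{probes}, which do not affect the dynamics. Take $N$ probes for each $j\ge1$, each $k$, and each $x$ in a grid of mesh $1/N$. A probe contains each potential particle of type $j$ and generation at most $L^2$ present at time $t_k$ independently, with probability $N_j^{-1}p_{1/N_j}(x,X)$, where $X$ is its position. If no living particle has generation above $L^2$, Hoeffding's inequality shows that w.h.p., for all $j,k,x$ with $\hat u^j_{t_k}(x)\le C$,
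\begin{equation}\label{probe}
\bigl|\text{fraction of the probes with no living member}-e^{-\hat u^j_{t_k}(x)}\bigr|\le\eps .
\end{equation}

\section{Main estimates}\label{sec3}

A \emph{gate} is the truth value of one of the following statements:
\begin{itemize}
\item a given potential particle is alive at time $t$;
\item a given copy ring is accepted;
\item no copy onto a given line occurs in $(s,t)$;
\item a given probe has no living member.
\end{itemize}
Here $s,t$ range over ring times and grid times. We regard gates as functions of the coins, computed after discarding all potential particles of generation above $L^2$. If none of those is ever alive, the gates describe the true system. A gate depends only on coins up to its own time.

For each cell and each threshold $\Theta$, let $l=\nu(\lfloor\Theta(z)/\nu\rfloor-1)$, where $z$ is the base point. Call $[l,l+3\nu]$ its \emph{window}. Before $\tau$ the threshold varies by $O(\eta)$ on the cell, so it stays at distance at least $\nu/2$ from the ends of its window. A ring whose mark lies in its window is a \emph{star}. Put $M_*=\eta^{-2}L^9$.

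\begin{enumerate}[label=\textup{PC\arabic*.},leftmargin=1.4cm]
\item For every solution there is a construction from the independent inputs $\omega,B,U$ and uniform variables $V=(V_k)$, in which $(u,w,b,\chi,B,U)$ has the law described in Section \ref{sec2}. The path on $[t_k,t_{k+1}]$ is a function of $V_0,\dots,V_k$, of $B,U$ up to $t_{k+1}$, and of the particle history up to $t_{k+1}$ with the classes hidden. W.h.p., before $\tau\wedge T$, all $\hat u^j$ are bounded by $C$, and at all grid times
\begin{equation}\label{close}
\|\hat w-w\|_\infty+\sum_{j\ge1}\|\hat u^j-u^j\|_\infty\le\eps .
\end{equation}
\item W.h.p., before $\tau\wedge T$, no living particle has generation above $L^2$. Each lineage makes at most $3L^5$ jumps from lines of level above $M_*$. There are at most $L^C$ lines of level at most $M_*$, and at most $L^C$ copies onto them. Moreover, $N^{-1}\sum_ap_{1/N}(\cdot,Y_a)\le2$.
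\item W.h.p.\ on $\{\tau>T\}$ there are a set $\cC$ of at most $L^C$ stars and, for each gate $g$, a set $\cC_g$ of at most $L^{2K}$ stars, with the following property. The value of $g$ does not change when the coins of stars outside $\cC\cup\cC_g$ are changed arbitrarily.
\end{enumerate}

We call $\cC_g$ the \emph{certificate} of $g$. The three conditions are verified in Sections \ref{sec4}--\ref{sec6}. We first show what they imply.

\begin{theorem}[Uniqueness for the localized equation]\label{thm:loc}
Any two solutions of \eqref{loc} with the given initial value have the same law on $\F_T\cap\{\tau_R>T\}$.
\end{theorem}

\begin{proof}
Primes refer to the second solution.

\step{Step 1. The coupling.}
Construct the first solution from $(\omega,B,U,V)$ by PC1. Construct the second from $(\omega,B',U,V')$, where $V'$ is independent and, on $[t_k,t_{k+1})$,
\[
\dot B'=\dot B+(2\kappa_0)^{-1/2}\lambda\eta\,(w-w')_{t_k}.
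\]
Switch off this shift as soon as $t_k\ge\tau\wedge\tau'$ or $h\sum_{i\le k}\|(w-w')_{t_i}\|_2^2>\eps^{1/3}$. By Girsanov's theorem, the law of $(\omega,B',U,V')$ has relative entropy at most $L^C\eps^{1/3}$ with respect to that of $(\omega,B,U,V')$. So $u'$ has the law of the second solution up to $o(1)$ in total variation. Also, Lemma \ref{lem:tau}, \eqref{probe}, PC1 and PC2 hold w.h.p.\ for both systems.

The shift cancels the term $\lambda\eta\chi w$ in \eqref{b}, up to the oscillation of $w$ and $w'$ over one step. As long as it is active and $\chi=\chi'$, we therefore have
\begin{equation}\label{bdiff}
\|b_t-b'_t\|_\infty\le\eps+\int_0^t\|f^0_s-f'^0_s\|_\infty\dd s .
\end{equation}

\step{Step 2. Suspect stars.}
Let $\mathcal S$ be generated by the inputs of the first system other than the marks, by its coins, by the set of stars, and by the probes. The first system uses the marks only through its coins, and each threshold and window is determined by earlier coins. Hence, given $\mathcal S$, the marks of the stars are independent. Each is uniform on the part of its window on one side of $\Theta_e$, an interval of length at least $\nu/2$.

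We work on the $\mathcal S$-measurable event that $\tau>T$ and the conclusions of PC2 and PC3 hold for the first system. Choose the certificates in an $\mathcal S$-measurable way.

Enlarge $\cC$ by the certificates of all copies onto lines of level at most $M_*$, and of the gates stating that no copy occurs in the intervals between them. Still $|\cC|\le L^C$. For a line $a$ at time $t_k$, follow its lineage until it reaches a level at most $M_*$. Let $\cC_{a,k}$ be the union of the certificates of the copies along this part, and of the intervals between them. By PC2, $|\cC_{a,k}|\le7L^{2K+5}$.

We define \emph{suspect} stars recursively in $k$. Call a set \emph{hit} at time $t_k$ if it contains a suspect star earlier than $t_k$. Let $\bar x$ be the grid point nearest to $x$, and put
\begin{align*}
\delta_k(x)&=\frac1N\sum_ap_{1/N}(x,Y_a)\1\{\cC_{a,k}\text{ is hit}\}
+\frac1N\#\{\text{probes at }(t_k,\bar x)\text{ whose certificate is hit}\},\\
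\Gamma_k&=C_1\eps+C_1h\sum_{i<k}e^{-c/(t_k-t_i)}\Bigl(\Gamma_i+\sum_{y\in Y}\delta_i(y)\Bigr),
\end{align*}
with $c$ from \eqref{delay}. A star $e$ at position $x_e$, with time in $[t_k,t_{k+1})$, is suspect if
\begin{equation}\label{suspect}
|a_e-\Theta_e|\le C_2\bigl(\eta\,\delta_k(x_e)+\Gamma_k\bigr).
\end{equation}
The constants $C_1,C_2$ are fixed in Step 4. These definitions do not involve the second system.

\step{Step 3. Suspect stars are rare.}
Let $\Lambda=(\log L)^3$. Let $q$ be the maximum of $e^{-\Lambda t_k}\Pp(e\text{ is suspect}\mid\mathcal S)$ over all $k$ and all stars $e$ in step $k$. Let $\bar\Gamma=\max_ke^{-\Lambda t_k}\E[\Gamma_k\mid\mathcal S]$. A union bound over certificates gives
\[
\E[\delta_k(x)\mid\mathcal S]\le CL^{2K+5}e^{\Lambda t_k}q .
\]
The right side of \eqref{suspect} depends only on $\mathcal S$ and on earlier marks. Also $e^{-c/s-\Lambda s}\le e^{-2\sqrt{c\Lambda}}$. Therefore
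\[
q\le\frac C\nu\bigl(\eta L^{2K+5}q+\bar\Gamma\bigr),\qquad
\bar\Gamma\le C\eps+Ce^{-2\sqrt{c\Lambda}}\bigl(\bar\Gamma+L^{2K+5}q\bigr).
\]
By \eqref{param}, $\eta L^{2K+5}/\nu\to0$, and $e^{-2\sqrt{c\Lambda}}$ is smaller than any power of $1/L$. Hence $q+\bar\Gamma\le L^C\eps$.

Since $e^{\Lambda T}=N^{o(1)}$, each star is suspect with conditional probability at most $\eps^{3/4}$. The same bound holds for the conditional means of $\delta_k(x)$ and $\Gamma_k$. We also have $\max_k\Gamma_k\le C\eps+Ch\sum_i(\Gamma_i+\sum_y\delta_i(y))$. By Markov's inequality, the following hold w.h.p.:
\begin{equation}\label{good}
\begin{gathered}
\cC\text{ contains no suspect star},\qquad\max_k\Gamma_k\le\sqrt\eps,\\
h\sum_k\int\delta_k(x)\dd x\le\sqrt\eps,\qquad\delta\le\sqrt\eps\ \text{ at every base point}.
\end{gathered}
\end{equation}
Since $U_z$ is independent of $u^1(z)$, we also have $|\kappa U_z-u^1(z)|>\eps^{1/3}$ at all base points, w.h.p.

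\step{Step 4. The two systems stay together.}
Suppose that all the preceding w.h.p.\ events occur and that $\tau_R>T$. We show by induction on $k$ that up to $t_k$ the shift is active, $\chi=\chi'$, $\tau'$ has not occurred, and the coins differ only at suspect stars.

Assume this up to $t_k$. A gate at a time up to $t_k$ whose certificate is not hit has the same value in both systems. To see this, apply PC3 to the assignment that uses the coins of the second system before $t_k$ and those of the first afterwards. In particular, the lines of level at most $M_*$ have the same history in both systems. If $\cC_{a,k}$ is not hit, line $a$ has the same lineage, and so the same spin. By \eqref{probe} and \eqref{close},
\begin{equation}\label{fielddiff}
|w-w'|(t_k,x)+\sum_{j\ge1}|u^j-u'^j|(t_k,x)\le C\bigl(\delta_k(x)+\eps\bigr).
\end{equation}
Now use \eqref{delay} and \eqref{bdiff}, and replace the time integrals by sums with the help of the H\"older bounds. For $C_1$ large, induction gives
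\[
\|b-b'\|_\infty(t_k)+\sum_j\|f^j-f'^j\|_\infty(t_k)\le\Gamma_k .
\]

At a base point, \eqref{good} and \eqref{fielddiff} give $|u^1-u'^1|\le C\sqrt\eps$. Thus $\chi=\chi'$ on the next step. They also show that the shift stays active.

Recall that $u^0=b+\eta w$, that $|w|,|w'|\le\eta$, and that $\kappa_0/\kappa^2=\eta$. By \eqref{thr}, corresponding thresholds differ at $x$ by at most $C_2(\eta\delta_k(x)+\Gamma_k)$, for $C_2$ large. This is $o(\nu)$, so the thresholds of the second system lie in the windows of the first. Hence a coin in step $k$ can differ only at a suspect star.

Finally, $|u-u'|\le C\sqrt\eps$ at the base points so far. The H\"older bounds give $|u-u'|\le3\kappa$ up to $t_{k+1}\wedge\tau'$. Since $\tau_R>T$, the time $\tau'_{2R}$ cannot occur in this step. By the event in Lemma \ref{lem:tau}, neither can $\tau'$. This completes the induction.

\step{Step 5. Conclusion.}
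We have shown that $\sup|u-u'|\le3\kappa$ on $[0,T]\times\Sp$, w.h.p.\ on $\{\tau_R>T\}$. This event is an open set of paths. Let $\Phi\ge0$ be bounded, Lipschitz, and zero outside it. Letting $N\to\infty$, we find that the mean of $\Phi$ under the first solution is at most its mean under the second. By symmetry the two means are equal, which proves the theorem.
\end{proof}

\section{Verification of PC1}\label{sec4}

Hiding the classes means that we observe only the point measure of each type $j\ge1$, together with the lines, their levels and their spins. In particular, we do not distinguish a parent from its child.

\begin{lemma}[The classes can be hidden]\label{lem:hide}
Suppose that the thresholds and $\chi$ are adapted to the observed history and to independent randomness. Given this information, the current classes are independent with probabilities $m_i/N_j$. In this filtration, each particle of type $j$ splits into two at rate $N_jc_j$ and dies at rate $N_jc_j$, in addition to the transitions (b).
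\end{lemma}

\begin{proof}
It suffices to check that the product law solves the filtering equation. Transitions (b)--(d), and the catalytic action of a particle, do not depend on its class. Divide the rates in (a) by $c_j$.

A birth produces the unordered pair of classes $\{i,i'\}$ with weight $2m_im_{i'}/N_j$ if $i<i'$, and $m_i^2/N_j$ if $i=i'$. This is $N_j$ times the law of two independent classes. An observed death has weight $(m_n/N_j)(4^n/m_n)=N_j$. Between observed events, the weight $m_i$ of class $i$ decreases at net rate
\[
m_i\bigl(m_i+2(N_j-2^i)\bigr)+4^i-4^{i-1}\1_{\{i\ge1\}}=2N_jm_i .
\]
This is proportional to $m_i$. So the product law is preserved in all three cases.
\end{proof}

Write $v=(w,u^1,\dots,u^{K-1})$. Let $\Pi(v)$ be the law of independent Poisson samples with intensity $N_ju^j$ for type $j\ge1$, and intensity $\frac12(1\pm w)$ on $\Sp\times[0,N]$ for lines of spin $\pm1$. Let $Q_k$ be the kernel of the observed particle system over step $k$.

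Let $\mathcal G_k$ be generated by $(u,w,b,U)$ up to $t_k$ and by $B$ up to $t_{k+1}$. The other noises are independent of $B$, so they remain white noises after this enlargement. In the step containing $\tau$, let $v$ continue after $\tau$ without noise.

\begin{lemma}[One-step consistency]\label{lem:step}
If $h$ is a sufficiently large negative power of $N$, then on $\{t_k<\tau\}$,
\[
\bigl\|\E[\Pi(v_{t_{k+1}})\mid\mathcal G_k]-\Pi(v_{t_k})Q_k\bigr\|_{\rm TV}
\le hN^{-1}+hN^C\,\Pp(\tau<t_{k+1}\mid\mathcal G_k).
\]
\end{lemma}

\begin{proof}
In this proof, the exponent in $N^C$ does not depend on $h$. Let $T_s$ be the semigroup of the particles with only the motion and the transitions (b) and (d). Then $\Pi(v)T_s=\Pi(S_sv)$, where $S_s$ is the noiseless flow of \eqref{loc} and \eqref{w} with $f$ frozen.

Fix $|F|\le1$, and put $\Psi_s(v)=\Pi(v)T_{h-s}F$. The functional derivatives of $\Psi_s$ are Poisson averages of finite differences. Those of order at most three are therefore bounded by $N^C$. Let
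\[
\mathcal L=\int\Bigl[\eta^{-2}(u^0u^1-\kappa_0\chi)\,\partial^2_{w(x)}+\sum_{j\ge1}u^ju^{j+1}\partial^2_{u^j(x)}\Bigr]\dd x .
\]
We apply It\^o's formula to $\Psi_s(v_{t_k+s})$. This is immediate for multiplicative $F$, when $\Psi_s$ is an exponential, and the resulting identity extends by a monotone class argument. With the H\"older bounds before $\tau$, it gives
\begin{equation}\label{first}
\E[\Pi(v_{t_{k+1}})F\mid\mathcal G_k]=\Psi_0(v_{t_k})+\int_0^h\mathcal L\Psi_s(S_sv_{t_k})\dd s+\text{error}.
\end{equation}
The error is at most $N^Ch^{1+\alpha}+hN^C\Pp(\tau<t_{k+1}\mid\mathcal G_k)$.

Next apply Duhamel's formula to the particle system started from $\Pi(v_{t_k})$. The expected number of pairs of splitting, death or copy events in one step is at most $N^Ch^{3/2}$. Up to this error, the rates may be integrated against $\Pi(S_sv_{t_k})$.

Under this law, different types are independent and $\E|\hat u^j-u^j|\le N_j^{-\alpha/3}$. Replacing $\hat u^j$ by $u^j$ in all rates therefore costs at most
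\[
Ch\eta^{-2}\sum_{j\le K-2}N_j^2N_{j+1}^{-\alpha/3}=o(h/N).
\]
We now use Mecke's formula. Splitting and dying, each at rate $N_j$, contribute $u^j(x)\partial^2_{u^j(x)}\Psi_s$ at $x$. For the lines,
\[
\partial^2_{w(x)}\Pi(v)F=\frac12\int_{0<l<l'<N}\Pi(v)\bigl[F^{++}-F^{+-}-F^{-+}+F^{--}\bigr]\dd l\dd l',
\]
where the signs are those of two added lines at $x$, of levels $l$ and $l'$. Each of the spin pairs $(+,-)$ and $(-,+)$ has intensity $(1-w^2)/4$. So copying at rate $\beta\dd\ell$ contributes $\frac12\beta(1-w^2)\partial^2_{w(x)}\Psi_s$. For $\beta=2\eta^{-2}\Theta^*u^1$ this is the first term of $\mathcal L$.

Thus $\Pi(v_{t_k})Q_kF$ also has the expansion \eqref{first}. It remains to take $h$ small.
\end{proof}

We now construct $u$ together with auxiliary samples $\xi_k^*$ whose law given $\mathcal G_k$ is $\Pi(v_{t_k})$. Let $\xi_0^*$ be the initial observed configuration.

At step $k$, produce a proposal with law $Q_k(\xi_k^*,\cdot)$. If the samples have agreed with the particle system so far, the proposal is the observed configuration at $t_{k+1}$. It has the required law by Lemma \ref{lem:hide}. Otherwise, simulate the proposal from $V_k$. In either case its law given $\mathcal G_k$ is $\Pi(v_{t_k})Q_k$.

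Given $\mathcal G_k$ and the proposal, use $V_k$ to draw $\xi^*_{k+1}$ from a maximal coupling of the two laws in Lemma \ref{lem:step}. Then draw the path on $[t_k,t_{k+1}]$ from its conditional law given $\mathcal G_k$ and a Poisson sample equal to $\xi_{k+1}^*$. By induction, the path has the correct law and $\xi_{k+1}^*$ is conditionally Poisson. After $\tau$, continue $u$ according to its conditional law.

The probability that a proposal is ever rejected is at most $C/N+hN^C\to0$. Poisson concentration and the H\"older bounds give \eqref{close} for all samples $\xi_k^*$, w.h.p. Finally, w.h.p.\ no step contains two births or immigrations, and no particle moves farther than $h^{1/3}$ in one step. Hence $\hat u^j\le C$ also between grid times. This proves PC1.

\section{Verification of PC2}\label{sec5}

Throughout this section we stop at $\tau\wedge T$, and when some $\hat u^j$ exceeds the bound in PC1.

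\subsection{Generations}

Give a particle of class $i$ and generation $g$ the weight $16^{-i}2^g$. For $i\ge1$, the transitions (a) change its weight, together with that of its children, at relative rate at most
\[
c_jm_i\Bigl(2+4\sum_{r\ge1}8^{-r}+4\bigl(\tfrac18-1\bigr)\Bigr)\le0 .
\]
For $i=0$ the relative rate is bounded. So the expected total weight at any stopping time is at most $N^C$. A particle of generation above $L^2$ has weight at least $N^{-C}2^{L^2}$. W.h.p.\ no such particle appears.

\subsection{Lineages}

The assertions about low lines and about the density of lines follow from first moments and Poisson concentration.

Divide the levels above $M_*$ into \emph{bands} $(M,(1+L^{-2})M]$. There are at most $2L^3$ bands, and levels decrease along a lineage. It therefore suffices to prove the following lemma.

\begin{lemma}\label{lem:band}
W.h.p.\ no lineage makes $L^2$ consecutive jumps within one band.
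\end{lemma}

\begin{proof}
Fix a band and put $s=L^8/M^2$. Write $\sum^+$ for sums over lines in the band and $\sum^-$ for sums over lines below it. The lines are stationary Poisson. Concentration and the Brownian modulus of continuity show that, except with probability $e^{-cL^2}$, at all times and all $z\in\Sp$,
\begin{equation}\label{lines}
\sum\nolimits^+p_s(z,Y_{a'})\le2L^{-2}M,\qquad M/2\le\sum\nolimits^-p_s(z,Y_{a'})\le2M .
\end{equation}
We also stop if \eqref{lines} fails. By the semigroup property, \eqref{lines} holds with $p_r$ for every $r\ge s$. By \eqref{heat}, its upper bounds hold for $r<s$ with the extra factor $\sqrt{s/r}$.

For a line $a$ in the band, define
\[
\psi_a^\pm=\sum\nolimits^\pm_{a'\ne a}\int_0^\infty e^{-r/s}\int P_r\hat u^1(z)\,p_r(Y_a,z)\,p_r(Y_{a'},z)\dd z\dd r .
\]
Then $\psi_a^\pm\le CMs=CL^8/M$. Put $\varphi(r)=P_{2r}\hat u^1(Y_a)$. By \eqref{heat}, $\sqrt r\,\varphi(r)$ is nondecreasing. Hence $\psi_a^-\ge cMs\,\varphi(s)$.

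We split the integral defining $\psi_a^+$ into three ranges. The range $r\ge s$ contributes at most $4L^{-2}\psi_a^-$. The range $N^{-20}\le r\le s$ contributes at most
\[
2L^{-2}Ms\,\varphi(s)\int_{N^{-20}}^s\frac{\dd r}r\le\frac CL\,\psi_a^- .
\]
The remaining range contributes at most $N^{-9}$. Thus
\begin{equation}\label{compare}
\psi_a^+\le CL^{-1}\psi_a^-+N^{-9}.
\end{equation}

Work in the filtration in which the classes are hidden. By Lemma \ref{lem:hide}, type $1$ branches critically in this filtration. Since $\psi_a^\pm$ is a resolvent and is linear in $\hat u^1$,
\begin{equation}\label{resolvent}
\dd\psi_a^\pm=\frac{\psi_a^\pm}s\dd t-\hat u^1(Y_a)\sum\nolimits^\pm_{a'\ne a}\dd\ell_{aa'}+O(Ms)\dd t+\dd(\text{martingale}).
\end{equation}
The term $O(Ms)$ comes from the transitions (b).

The copy rates lie between $\underline\beta\hat u^1\dd\ell$ and $\overline\beta\hat u^1\dd\ell$, where $\underline\beta=c\eta^{-2}$ and $\overline\beta=C\eta^{-2}$. Set $\psi_a=3\overline\beta\psi_a^+-\frac12\underline\beta\psi_a^-$. Since $M\ge M_*$, we have $|\psi_a|\le1/2$. By \eqref{compare}, $\psi_a/s\le1$.

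Let $g_a$ be the number of jumps within the band made by the current lineage of $a$, and let
\[
Z=\sum\nolimits^+2^{g_a}(1+\psi_a).
\]
A copy from $a$ to a higher line of the band increases $Z$ by at most $3\cdot2^{g_a}$. A copy onto $a$ from below the band resets $g_a$ to zero, and changes $Z$ by at most $\frac32-\frac122^{g_a}$. Copies do not coincide with jumps of $\psi_a$.

The terms proportional to $2^{g_a}$ are cancelled by the local time terms in \eqref{resolvent}. So the drift of $Z$ is at most $CZ$ plus $\frac32$ times the total copy rate. It follows that $\E Z\le N^4$ at any stopping time. Consequently, the probability that some $g_a$ reaches $L^2$ is at most $2N^42^{-L^2}$. A union bound over the bands completes the proof.
\end{proof}

\section{Verification of PC3}\label{sec6}

A $q$-random restriction leaves each Boolean variable free with probability $q$, and otherwise fixes it to a fair bit, independently. A $k$-CNF is a conjunction of clauses, each a disjunction of at most $k$ literals.

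\begin{lemma}[{\citealp[Lemma 3.8]{Has}}]\label{lem:has}
Let $F_1,\dots,F_m$ be $k$-CNFs, and apply a $q$-random restriction. Except with probability at most $m(24qk)^t$, there is a decision tree of depth at most $t$ with the following property. At each of its leaves, every restricted $F_i$ is computed by a decision tree of depth at most $\log_2(2m)$.
\end{lemma}

\subsection{The gates form a circuit of bounded depth}

A potential particle is alive at time $t$ exactly when three conditions hold. The rings that created it and its ancestors are accepted. No demotion ring of any of these particles is accepted between its birth and the next birth on this line of descent, or time $t$ for the last one. No killing ring occurs in these intervals.

For type $K-1$, this is a conjunction of coins and negated coins. For type $j\le K-2$, it is a conjunction of gates of type $j+1$, negations of such gates, and possibly an immigration coin. A copy gate is the conjunction of a coin and a gate of type $1$. The remaining gates are conjunctions of negated gates. Thus the gates form $K+1$ layers, and each gate is a conjunction of literals from the coins and the lower layers.

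A potential particle of type $K-1$ has at most $N^C$ rings on average. For $j\le K-2$, this bound is multiplied by the number of potential particles of type $j+1$. We keep $L^2$ generations. By induction and Markov's inequality, w.h.p.\ the logarithm of the number of retained particles of type $j$ is at most $CL^{2(K-j)+1}$. So the total number $m$ of gates satisfies
\[
k:=\lceil\log_2(2m)\rceil\le L^{2K}.
\]
Condition on this circuit. It is independent of the marks.

\subsection{Restrictions}

The windows depend on the marks. However, they belong to a deterministic list of at most $2^{D}$ tables, with $D\le L^C$. Fix one table.

Let $c_0=1/(4R)$. For each ring, condition on whether its mark lies in the enlarged window $[l-c_0,l+3\nu+c_0]$. If it does not, condition also on the side on which it lies; the coin is then a constant. Each remaining ring is independently a star with probability
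\[
\frac{3\nu}{2c_0+3\nu}\le(48k)^{-(K+1)},
\]
by \eqref{param}, and otherwise its coin is a fair bit. This restriction can be obtained from $K+1$ successive $(48k)^{-1}$-random restrictions, followed by a further restriction.

Suppose that after $i-1$ of these restrictions there is a decision tree of depth $d_{i-1}$ such that, at each leaf, all gates in the first $i-1$ layers have decision trees of depth at most $k$. This is true for $i=1$ with $d_0=0$. At each leaf, every gate in layer $i$ is then a $k$-CNF.

Apply Lemma \ref{lem:has} at each leaf, with $t=d_{i-1}+2D+k$. The total failure probability is at most $2^{d_{i-1}}m2^{-t}\le2^{-2D}$. Otherwise the same assertion holds for $i$ layers, with $d_i=d_{i-1}+t$. Further restrictions preserve it. Thus $d_{K+1}\le L^C$.

Taking a union bound over the $2^D$ tables, and $D\ge L$, we find that w.h.p.\ such a tree exists for every table, and in particular for the realized one. Evaluate this tree on the actual coins of the stars, and let $\cC$ be the set of stars it queries. At the leaf reached, let $\cC_g$ be the set of stars queried by the tree for $g$. These sets satisfy PC3. The proof of Theorem \ref{thm:loc} is now complete.

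\section{Cutting the circle}\label{sec7}

We return to \eqref{fx}. The set of solution laws with a given initial value is convex, because it is defined by a martingale problem. For two such laws $P,P'$, let $\bar P=(P+P')/2$. Let $Z$ be the right-continuous density process of $P$ with respect to $\bar P$, in the usual augmentation of the canonical filtration.

\begin{proposition}[Short-time uniqueness]\label{prop:short}
If the initial value $v$ is regular and H\"older continuous, then almost surely $Z=1$ on an initial time interval of positive length.
\end{proposition}

\begin{proof}
If one type is strictly positive, relabel it as type $0$ and apply Theorem \ref{thm:loc}. Otherwise, consider an endpoint of the arcs in the definition of regularity. In a small neighborhood of it, $v\in S$ and the positive types of both adjacent arcs are positive. Shrinking successively, we find a closed interval in this neighborhood on which each type is either strictly positive or identically zero. Call it a \emph{barrier}.

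On a barrier there are three kinds of types:
\begin{itemize}
\item \emph{absent} types, whose catalysts are positive because $v\in S$;
\item \emph{quiet} types, which are positive with an absent catalyst;
\item \emph{noisy} types, which are positive with a positive catalyst.
\end{itemize}
For notation, we write each barrier as $[-7,7]$. Its actual length affects only the constants.

\step{Step 1. Absent types remain absent.}
We use the argument of \citet{Isc}. Suppose that $u^j=0$ on $[-r-1,r+1]$ at a stopping time, and stop when the catalyst falls below a constant $c>0$ there or $u$ exceeds a constant. Let $\psi$ be a smooth cutoff supported in this interval and equal to one near $[-r,r]$. For $A$ large, the functions $\phi_n=A\psi/((|x|-r)_+^2+1/n)$ satisfy
\[
\tfrac12\phi_n''\le\tfrac12c\gamma_j\phi_n^2-n\1_{[-r,r]}+C .
\]
Hence $\exp(-\langle u^j_t,\phi_n\rangle-n\int_0^t\int_{-r}^ru^j+Ct)$ is a submartingale, with time measured from the stopping time. Letting $n\to\infty$ shows that $u^j$ vanishes on $[-r,r]$ up to the stopped time $t$ with probability at least $e^{-Ct}$. So it vanishes there for a positive time, almost surely.

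Thus the absent types vanish on $[-6,6]$ for a positive time, and on $[-5,5]$ for a strictly longer time, provided the catalysts stay positive.

\step{Step 2. The blocks.}
Remove $(-1,1)$ from each barrier. What remains is a union $\Sp$ of intervals, and on each of them some type is initially strictly positive. We define $\tilde u$ on $\Sp$, with $\tilde u_0=v$, and $\tilde u=u$ outside the \emph{collars} $1\le|x|<4$. On the collars, absent types are zero.

For a quiet type, let $\bar v$ be the Neumann heat flow on $\Sp$ started from $v^j$. Let $\phi$ be a smooth cutoff equal to $1$ for $|x|\ge3$ and $0$ for $|x|\le2$. Put $\tilde u^j=\bar v+\phi(u^j-\bar v)$. This function solves the heat equation on the collars with source $\1_D(f^j-\tilde u^j)$, where $D=\{2\le|x|\le3\}$ and
\[
f^j=\tilde u^j-\phi'\partial_x(u^j-\bar v)-\tfrac12\phi''(u^j-\bar v).
\]
On $(-4,4)$, the function $u^j$ solves the heat equation with boundary values $\tilde u^j(\pm4)$. Moreover, $u^j-\bar v$ vanishes initially near $D$. Hence $f^j$ has the form \eqref{delay} with $Y=\{\pm4\}$, and $f^j(0,\cdot)=v^j>0$.

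For the noisy types, let $\sigma_j(u)=\sqrt{\gamma_ju^ju^{j+1}}$. We truncate it so that it is Lipschitz, bounded above and below, and unchanged near the initial range. Put $d=4-|x|$ and $\mathcal V=28/d^2$. On the collars solve
\begin{equation}\label{copy}
\partial_t\tilde u^j=\tfrac12\Delta\tilde u^j-\mathcal V(\tilde u^j-u^j)+\sigma_j(\tilde u)\dot W^j,
\end{equation}
with the Neumann condition at $|x|=1$. By Lemma \ref{lem:match}, $(\tilde u-u)/d^2$ is continuous up to $d=0$ and vanishes initially. So $\tilde u$ matches $u$ at $|x|=4$ with no boundary term.

Choose $R$ so that the initial block data satisfy the inequalities defining $\tau_R$. Let $\theta_2$ be the first time, capped at $1$, at which one of the following happens:
\begin{itemize}
\item $\tilde u$ reaches $\tau_R$;
\item a positive type of $u$ or $\tilde u$ on a barrier leaves a fixed open neighborhood of its initial range, on which no truncation is active;
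\item $|\tilde u-u|\ge d^2$ somewhere on a collar;
\item an absent type is nonzero on $[-5,5]$.
\end{itemize}
Define $\theta_1\le\theta_2$ in the same way with $[-6,6]$ in the last condition. Then $\theta_1>0$.

For noisy types, $W^j$ on a barrier is a functional of $u$ up to $\theta_2$. Hence the construction made under $\bar P$ is also valid under $P$.

\step{Step 3. Removing the singular drift.}
On the collars, for noisy types and up to $\theta_2$, define
\[
\dot{\tilde W}{}^j=\dot W^j-\mathcal V(\tilde u^j-u^j)/\sigma_j(\tilde u).
\]
The added drift is bounded. After the corresponding Girsanov transformation, $\tilde u$ solves \eqref{loc} on $\Sp$ up to $\theta_2$, with the types relabelled cyclically on each interval. Continue it after $\theta_2$ as a weak solution.

The noises on the removed intervals $(-1,1)$ are independent of those driving $\tilde u$, so we may condition on them at time zero. By Theorem \ref{thm:loc}, the joint law of these noises and of $\tilde u$ up to $\tau_R$ does not depend on the solution we started from. On the collars, $\tilde W$ is a functional of $\tilde u$ as long as its coefficient is nondegenerate.

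\step{Step 4. Recovering $u$.}
On $(-4,4)$ and up to $\theta_2$, the absent types are zero and the quiet types are determined by their boundary values. Extend $\mathcal V$ by zero and $\tilde W$ by $W$ on $(-1,1)$. The noisy types solve
\begin{gather*}
\partial_tu^j=(\tfrac12\Delta-\mathcal V)u^j+\mathcal V\tilde u^j+r_j(u)+\sigma_j(u)\dot{\tilde W}{}^j,\\
r_j(u)=\mathcal V(\tilde u^j-u^j)\Bigl(\frac{\sigma_j(u)}{\sigma_j(\tilde u)}-1\Bigr).
\end{gather*}
Clip each component of $u-\tilde u$ to $[-d^2,d^2]$ inside $r_j$. This changes nothing before $\theta_2$, and it makes $r_j$ bounded and Lipschitz, uniformly in $x$.

The kernel of $\frac12\Delta-\mathcal V$ is dominated by the heat kernel, and the potential kills a Brownian path before it reaches $\pm4$. Picard iteration therefore gives a unique bounded-moment solution, which is a functional of $\tilde u$ and the noises in Step 3.

The time $\theta_1$ is a functional of the same data. Indeed, if an absent type enters $[-6,6]$ before the other conditions fail, then by Step 1 it does so strictly before $\theta_2$, and this is visible in $\tilde u$. The Girsanov density at $\theta_1$ is also such a functional.

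Consequently, $(\theta_1,u_{\cdot\wedge\theta_1})$ has the same law under $P$ and $\bar P$. This gives $Z=1$ on $[0,\theta_1)$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $\theta=\inf\{t:Z_t\ne1\}$. The laws $P$ and $\bar P$ agree on the sets $A\cap\{\theta>t\}$ with $A\in\F_t$. By continuity of the paths, they agree on the $\sigma$-field generated by $(\theta,u_{\cdot\wedge\theta})$.

Given this $\sigma$-field, on $\{\theta<\infty\}$, the conditional laws of $u_{\theta+\cdot}$ are solutions started from $u_\theta$. Their density process is $Z_{\theta+\cdot}$. On $\{\theta<\zeta\}$ the state $u_\theta$ is regular and H\"older continuous. Proposition \ref{prop:short} then gives $Z=1$ on an interval $[\theta,\theta+\delta)$ with $\delta>0$, which contradicts the definition of $\theta$. Hence $\theta\ge\zeta$ almost surely.
\end{proof}

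\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $K=3$ and $v^0+v^1+v^2>0$. By compactness, $\T$ can be divided into closed arcs on each of which some type is strictly positive. Merge adjacent arcs that use the same type. At each remaining endpoint two different types are positive, and for $K=3$ this means that $v(x)\in S$. So $v$ is regular.

It remains to show that $\Sigma=u^0+u^1+u^2$ stays strictly positive. We recall the argument of \citet{Mue}. The sum solves $\partial_t\Sigma=\frac12\Delta\Sigma+H\Sigma\dot W$, with $H$ bounded and predictable. Let $\theta_n$ be the first time that $\min\Sigma\le2^{-n}\min\Sigma_0$.

By linearity and comparison, after $\theta_n$ the process $\Sigma$ dominates $2^{-n}\min\Sigma_0$ times the solution of the same equation started from $1$. That solution stays above $1/2$ for a fixed positive time with conditional probability at least $1/2$, uniformly in $n$. Hence $\theta_n\to\infty$, so $\zeta=\infty$. Theorem \ref{thm:all} completes the proof.
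\end{proof}

\appendix
\section{The matching lemma}

We use $x=d$ as the coordinate on a collar. In the application we stop the noise when $u$ leaves the range where $\sigma$ is untruncated, and let $u$ continue by the heat flow. The quiet types are regarded as given coefficients. They are the same for $u$ and $\tilde u$ when $x\le1$.

\begin{lemma}\label{lem:match}
Let $u$ be a bounded solution of $\partial_tu=\frac12\Delta u+\sigma(t,x,u)\dot W$ on a neighborhood of $[0,3]$, with H\"older initial value. Let $\tilde\sigma$ be predictable, bounded, Lipschitz in $u$, and equal to $\sigma$ for $x\le1$. Put $\mathcal V=28/x^2$. Then
\[
\partial_t\tilde u=\tfrac12\Delta\tilde u-\mathcal V(\tilde u-u)+\tilde\sigma(t,x,\tilde u)\dot W,\qquad\tilde u_0=u_0,
\]
has a strong solution on $(0,3]$, with the Neumann condition at $3$. The function $(\tilde u-u)/x^2$ extends continuously by zero to $x=0$.
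\end{lemma}

\begin{proof}
The kernel $k_t$ of $\frac12\Delta-\mathcal V$ satisfies $k_t\le Ct^{-1/2}$ and $\int_0^t\int k_s(x,y)\mathcal V(y)\dd y\dd s\le1$. Picard iteration in the mild equation gives a solution with bounded moments of all orders.

On $(0,1)$ the difference $z=\tilde u-u$ solves $\partial_tz=(\frac12\Delta-\mathcal V)z+H\dot W$, with $|H|\le C|z|$ and $z_0=0$. The functions $x^8$ and $x^{-7}$ are harmonic for this operator. So Brownian motion killed at rate $\mathcal V$ never reaches $0$, and it reaches $1$ from $x$ with probability at most $x^8$.

Let $k^D$ be the kernel with the Dirichlet condition at $1$. The Burkholder--Davis--Gundy inequality gives, for $q\ge2$,
\[
\|z_t(x)\|_q^2\le Cx^8+C\int_0^t(t-s)^{-1/2}\int_0^1k^D_{t-s}(x,y)\|z_s(y)\|_q^2\dd y\dd s .
\]
The function $x^8+\delta$ is excessive for $k^D$. Apply Gronwall's lemma to $\sup_x\|z_t(x)\|_q^2/(x^8+\delta)$ and let $\delta\downarrow0$. This yields $\|z_t(x)\|_q\le Cx^4$.

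In particular, $\mathcal Vz$ is bounded in $L^q$. Extended by zero to $x\le0$, the process $z$ solves an ordinary stochastic heat equation with coefficients bounded in $L^q$. Its increments are therefore H\"older in $L^q$. Interpolating with the bound $Cx^4$ shows that the same is true of $z/x^2$, with a positive exponent independent of $q$. Kolmogorov's criterion completes the proof.
\end{proof}

\end{document}
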